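\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Bal}{\mathfrak B}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\avg}{avg}

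\begin{document}

\title[Toroidal moments]{Toroidal moments of Dirichlet $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fouvry, Kowalski and Michel asked for the average of a product of Dirichlet
$L$-functions whose characters are monomials in several varying characters of a
prime modulus. We solve this problem over $\F_q[T]$, for any number of characters
and of factors, with a power saving as the degree of the modulus grows. The field
is fixed and large in terms of the monomials, and finitely many characteristics
are excluded. The proof uses vanishing cycles along a singular locus to show that
the average satisfies an approximate linear recurrence as points are added to the
modulus.
\end{abstract}

\maketitle

\section{Introduction}

This paper evaluates averages of products such as
\[ L(\tfrac12,\chi^{a_1})\cdots L(\tfrac12,\chi^{a_k})
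\qquad\text{and}\qquad
\bigl|L(\tfrac12,\chi_1)L(\tfrac12,\chi_2)L(\tfrac12,\chi_1\chi_2)\bigr|^{2k} \]
over the Dirichlet characters of one prime modulus in $\F_q[T]$. These are the
\emph{toroidal averages} of Fouvry, Kowalski and Michel. They posed the problem of
finding the asymptotics in general, and raised it for function fields as well
\cite[\S2, (1) and (8)]{FKM}.

Fix nonzero vectors $a_1,\dots,a_k\in\Z^r$, not necessarily distinct. Call a prime
$p$ \emph{admissible} if it is odd and some $b\in\Z^r$ has $a_i\cdot b\not\equiv0
\bmod p$ for all $i$. All but finitely many primes are admissible. Let
$P\in\F_q[T]$ be monic and irreducible of degree $d$. For a character $\chi$ modulo
$P$, write
\[ \Lambda(x,\chi)=\sum_{f\text{ monic}}\chi(f)|f|^{-1/2}x^{\deg f},
\qquad |f|=q^{\deg f}, \]
so that $\Lambda(q^{-\alpha},\chi)=L(\frac12+\alpha,\chi)$. For a tuple
$\chi=(\chi_1,\dots,\chi_r)$ and $v\in\Z^r$, put $\chi^v=\prod_j\chi_j^{v_j}$. The
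\emph{parity} of $\chi$ is its restriction to $\F_q^\times$. Let $X(P,\theta)$ be
the set of tuples of parity $\theta$, and let
\[ M(P,\theta;x)=\frac1{|X(P,\theta)|}
\sum_{\substack{\chi\in X(P,\theta)\\ \chi^{a_1},\dots,\chi^{a_k}\neq1}}
\ \prod_{i=1}^k\Lambda(x_i,\chi^{a_i}). \]

The main term is built from the Euler product
\[ D(a;x)=\prod_{\pi\ne P}B_\pi(a;x),\qquad
B_\pi(a;x)=\sum_{\substack{v_1,\dots,v_k\ge0\\ \sum v_ia_i=0}}\ \prod_{i=1}^k
\bigl(|\pi|^{-1/2}x_i^{\deg\pi}\bigr)^{v_i}. \]
For $S\subset\{1,\dots,k\}$, let $a^S$ and $x^S$ be obtained by replacing $a_i$ with
$-a_i$ and $x_i$ with $x_i^{-1}$ for $i\in S$. Call $S$ \emph{symmetric} if the
multiset $\{a_i\}_{i\in S}$ is stable under negation. Put
\[ \cM(P,\theta;x)=\sum_{S\text{ symmetric}}D(a^S;x^S)\prod_{i\in S}X_i(x_i),\qquad
X_i(x)=\begin{cases}x^{d-1}&\text{if }\theta^{a_i}\ne1,\\[2pt]
x^{d-2}\dfrac{1-q^{-1/2}x}{1-q^{-1/2}x^{-1}}&\text{if }\theta^{a_i}=1.\end{cases} \]
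The summands continue meromorphically to a neighborhood of the torus
$\T=\{|x_1|=\dots=|x_k|=1\}$, and their poles there cancel (Lemma~\ref{mainterm}).

\begin{theo}\label{main}
There are $\delta>0$, $q_0$ and $d_0$, depending only on $a_1,\dots,a_k$, with the
following property. If $q\ge q_0$ is a power of an admissible prime and $d\ge d_0$,
then for all $P$ of degree $d$, all $\theta$ and all $x\in\T$,
\[ |M(P,\theta;x)-\cM(P,\theta;x)|\le q^{-\delta d}. \]
\end{theo}

For $v\in\Z^r$, let $k_v$ be the number of $i$ with $a_i=v$. Let
$\kappa=\sum_{\pm v}k_vk_{-v}$, the sum being over the pairs $\{v,-v\}$.

\begin{corollary}\label{central}
For fixed $q$ as in Theorem~\ref{main}, as $d\to\infty$,
\[ M(P,\theta;1,\dots,1)\sim d^{\kappa}\,
\prod_{\pm v}\ \prod_{j=0}^{k_v-1}\frac{j!}{(j+k_{-v})!}\
\prod_\pi(1-|\pi|^{-1})^{\kappa}B_\pi(a;1,\dots,1). \]
\end{corollary}

So each pair $\pm v$ contributes an independent random matrix factor, and the other
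linear relations among the $a_i$ appear only in the Euler product. For example,
the average of
$|L(\frac12,\chi_1)L(\frac12,\chi_2)L(\frac12,\chi_1\chi_2)|^{2k}$ is asymptotic to a
constant times $d^{3k^2}$, for every odd $q$ that is large in terms of $k$. When
$r=1$ and half of the $a_i$ are $1$ and half are $-1$, the function $\cM$ is the
prediction of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}.

Over the integers, the case $r=1$, $k=2$ is settled in \cite{FKM}, and the case
$r=1$, $k=3$ is studied in \cite{FKMS}. Zacharias \cite{Zach} evaluated a twisted
cubic moment, and Young \cite{Young} obtained a power saving in the fourth absolute
moment. In higher rank, Bettin \cite{Bettin} and Nordentoft \cite{Nord} treated
certain moments over tuples subject to a single relation such as
$\chi_1\cdots\chi_k=1$. The general problem is open there. It contains the
Lindel\"of hypothesis for prime moduli.

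Over a fixed finite field, Tamam \cite{Tamam} and Andrade and Yiasemides \cite{AY}
found asymptotics for the fourth absolute moment, and Gao and Zhao \cite{GZ} found
the order of magnitude of all absolute moments to a prime modulus. For the modulus
$T^n$ in large characteristic, Sawin evaluated moments with any number of factors
$L(s,\chi)$ and at most one conjugate factor \cite{SawShort,SawRep}. He also reduced
the balanced moments of that family to a cohomological hypothesis \cite{SawRep}.
For quadratic characters and large $q$, all moments were obtained through homological
stability in \cite{BDPW,MPPR}. We know of no earlier evaluation of general toroidal
averages over a fixed global field.

\vspace{10pt}

After restricting to a generic one-parameter subgroup, we must count solutions of a
congruence $\prod f_i^{e_i}\equiv1\bmod P$. We use the technique of Sawin
\cite{SawShort}, which builds on Hast and Matei \cite{HM}: the high-degree
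cohomology of such a variety is controlled by vanishing cycles on its singular
locus, and Katz's Betti number bounds turn this control into estimates for fixed
$q$. Here the singular locus meets the diagonal $\prod f_i^{e_i}=1$ in a set so large
that its dimension gives nothing beyond the Riemann hypothesis. We therefore
have to find cancellation in the vanishing cycles themselves.

To do so we add one point to the modulus for each set $S$ with $\sum_{i\in S}e_i=0$.
At that point we impose a condition which excludes the diagonal after Poisson
summation in the variables of $S$. Sections \ref{s-geom} and \ref{s-van} prove a
power saving for the modified sum. Section~\ref{s-zeta} reads this bound as a
recurrence for the moments, and solves the recurrence. Section~\ref{s-proofs}
returns to arbitrary $r$ and fixed $q$.

Several other ingredients have precedents. The complex $\mu$ below is a version of
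the microlocalization of \cite{KS}, and Lemma~\ref{stalk} is a form of dimensional
reduction, for which see \cite[Appendix A]{Dav}. Comparing a counting problem with
the one obtained by adding a point is the idea of homological stability, as in
\cite{EVW}. Matching each main term with the coefficients near one corner of the box
of degrees is an idea of \cite{SawRep}. We have not tried to optimize $\delta$ or
$q_0$, and the proof says nothing about small $q$.

\section{Geometric setup}\label{s-geom}

Fix nonzero integers $e_1,\dots,e_k$. In this section and the next we work over
$\overline\F_p$, where $p\nmid 2e_1\cdots e_k$, and constants in $O(\cdot)$ depend
only on $e$. Complexes are bounded and constructible, with coefficients in
$\overline{\mathbb Q}_\ell\cong\mathbb C$. Tate twists are omitted until weights
are needed. We write $\cL(g)$ for the Artin--Schreier sheaf attached to a function
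$g$ and a fixed nontrivial character $\psi$ of $\F_p$. Equivariance is meant in the
weak sense: the pullbacks by the action and by the projection are isomorphic.

\subsection{Stationary phase}

Let $Y$ be a variety, $\varepsilon$ the coordinate on $\Aff^1$, and
$\lambda=1/\varepsilon$. For a complex $\cA$ on $Y\times\Gm$, put
$\Psi\cA=i^*Rj_*\cA$, where $j$ and $i$ are the inclusions of $\varepsilon\ne0$ and
$\varepsilon=0$ in $Y\times\Aff^1$. The functor $\Psi$ commutes with smooth pullback,
proper pushforward, exterior product with a complex on another variety, and tensor
product with a lisse sheaf on $Y$. It changes perverse degrees by at most one.

\begin{lemma}\label{nonstat}
Let $\pi:Y\to B$ be smooth, let $\sigma$ and $g$ be functions on $B$ and $Y$
respectively, and let $\cH$ be a complex on $B\times\Gm$. Extend
$\pi^*\cH\otimes\cL(\lambda g/\sigma)$ by zero across $\sigma=0$. Then $\Psi$ of this
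complex vanishes at every point where $dg$ is nonzero on the fiber of $\pi$.
\end{lemma}

\begin{proof}
Near such a point $(\pi,g)$ is smooth, so we may assume $Y=B\times\Aff^1$ with $g$
the second coordinate. The extension by zero of $\cL(g/s)$ to the $(g,s)$-plane is
universally locally acyclic over the $s$-line \cite[1.3.1.2]{Lau}. Its pullback
$\overline\cL$ under $s=\varepsilon\sigma$ is thus locally acyclic over
$B\times\Aff^1$. Hence
$Rj_*(\pi^*\cH\otimes\overline\cL)=\pi^*Rj_*\cH\otimes\overline\cL$
\cite[Th.\ finitude, App.\ 2.10]{SGA}. This vanishes on $\varepsilon=0$.
\end{proof}

We often apply this after pulling back along the action of a group under which $\cH$
is equivariant up to a lisse twist. The condition is then that $\sigma$ times the
derivative of the phase along the group be nonzero. To show that $\Psi$ commutes
with a compactly supported pushforward along a vector space, we compactify by
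a projective space and use the lemma to see that $\Psi$ vanishes at infinity.

\begin{lemma}\label{morse}
Let $B$ be affine and let $\cH$ be a complex on $B\times\Gm$. Let $g$ be a function
on an affine \'etale neighborhood of $B\times0$ in $B\times\Aff^n$ that vanishes to
second order along $B\times0$, with invertible Hessian determinant $H$. If $\cK_2$
is the quadratic Kummer sheaf, then
\[ \Psi(\cH\otimes\cL(\lambda g))|_{B\times0}\cong
\Psi(\cH\otimes\cK_2(\lambda^n))\otimes\cK_2(H)[-n]. \]
\end{lemma}

\begin{proof}
Write $g=v^{\mathsf T}G(v)v$ with $G$ symmetric. As $p$ is odd, $G(0)^{-1}G(v)$ has a
square root equal to the identity along $B\times0$, defined on an \'etale neighborhood
and self-adjoint for $G(0)$. Multiplying $v$ by it reduces us to
$g=v^{\mathsf T}G(0)v$. Apply Lemma~\ref{nonstat} to the action of $GL_n$. It shows
that $\Psi$ is supported on $v=0$ and commutes with pushforward along $v$. That
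pushforward is a quadratic Gauss sum.
\end{proof}

\begin{lemma}\label{braden}
Let $\Gm$ act on vector spaces $V^+$ and $V^-$ with positive and negative weights
respectively, and trivially on $Y$ and on $\varepsilon$. Let $\cA$ be an equivariant
complex on $Y\times V^+\times V^-\times\Gm$ that vanishes where the $V^+$-coordinate
is $0$. Then $R\Gamma_c(y\times0\times V^-,\Psi\cA)=0$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Let $L$ be $*$-restriction to $V^-$ followed by $!$-pushforward along $V^-$. By
Braden's theorem \cite{Braden,Richarz}, on equivariant complexes $L$ agrees with
$!$-restriction to $V^+$ followed by $*$-pushforward along $V^+$. The first
description commutes with $i^*$ and the second with $Rj_*$. So
$L\Psi\cA=\Psi L\cA=0$.
\end{proof}

\subsection{The complexes}

Put $\Pi(u)=\prod u_i^{e_i}$. Call $S\subset\{1,\dots,k\}$ \emph{balanced} if
$\sum_{i\in S}e_i=0$, and let $\Bal$ be the set of balanced sets, including
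$\emptyset$. Let $e^S$ be $e$ with the signs changed on $S$, and let $\Pi^S$ be the
corresponding monomial.

\begin{defi}
A \emph{local sheaf} is a perverse sheaf $\cF$ on $\Gm\times\Aff^k$ whose pullback under
the action $s\cdot(\gamma,u)=(\gamma\Pi(s)^{-1},su)$ of $\Gm^k$ is isomorphic to
$\cK_1\boxtimes\dots\boxtimes\cK_k\boxtimes\cF$. Here the $\cK_i$ are Kummer sheaves
such that $\bigotimes_{i\in S}\cK_i$ is trivial for all $S\in\Bal$.

For $S\in\Bal$, let $\cF^S$ be the Fourier transform of $\cF$ in the variables
$u_i$, $i\in S$, with kernel $\cL(\sum_{i\in S}e_iu_i\xi_i)$, normalized to preserve
perversity and weights.
\end{defi}

Then $\cF^S$ is a local sheaf for $e^S$, with $\cK_i$ inverted for $i\in S$. The
balanced sets of $e^S$ are the symmetric differences $S\triangle S'$ with
$S'\in\Bal$, and $(\cF^S)^{S\triangle S'}=\cF^{S'}$. Scaling all the variables of a
balanced set by a common factor does not change a local sheaf.

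Let $Q(t)$ be monic and squarefree of degree $m$, with set of roots $Z$. Put $N=m-2$
and $A=\overline\F_p[t]/Q$, with the pairing
\[ \langle f,g\rangle=\sum_{y\in Z}\operatorname{Res}_y\frac{fg\,dt}{Q}
=\sum_{y\in Z}\frac{f(y)g(y)}{Q'(y)}. \]
Let $E_n$ be the space of polynomials of degree at most $n$, and identify $A$ with
$E_{m-1}$. Then $E_n^\perp=E_{N-n}$. For $f\in E_n$ we put
$\ord_\infty f=n-\deg f$.

Let $\eta>0$ be small in terms of $e$, and let $m$ be large in terms of $e$ and
$\eta$. Fix distinct points $w$ and $z_S$ ($S\in\Bal$) of $Z$, and call the other points
of $Z$ \emph{ordinary}. Fix integers $0\le n_i\le N$, with sum $|n|$, and a
function
\[ W=(t-w)^{\nu}\prod_{S\in\Bal}(t-z_S)^{\nu_S},\qquad |\nu_S|\le\eta m,\qquad
\nu+\sum_S\nu_S+\sum_ie_in_i=0. \]
Finally fix local sheaves $\cF_y$, for $y\in Z$, that satisfy two conditions.
\begin{itemize}
\item[(O)] If $y$ is ordinary, then for some $S\in\Bal$ the sheaf $\cF_y^S[-k]$ is a
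product of Kummer sheaves in the $u_i$ on the set
$\{u\in\Gm^k,\ \gamma W(y)\Pi^S(u)=1\}$, extended by zero.
\item[(V)] The sheaf $\cF_{z_S}^S[-k-1]$ is the extension by zero of the constant
sheaf on $\{u\in\Gm^k\}$ if $\nu_S\ne0$, and on
$\{u\in\Gm^k,\ \gamma W(z_S)\Pi^S(u)\ne1\}$ if $\nu_S=0$.
\end{itemize}
These conditions are preserved, after relabeling the $z_{S'}$, if we replace $e$ by
$e^S$, each $\cF_y$ by $\cF^S_y$, and $n_i$ by $N-n_i$ for $i\in S$. A superscript
$S$ will refer to these transformed data.

Let $\cF=\boxtimes_y\cF_y$ on $A^\times\times A^k$, and let $\cF^\natural$ be the
$!$-pushforward of $\cF(c\gamma,u)$ along the scalar $c\in\Gm$. Put
$E=\prod_i(E_{n_i}\setminus0)$, and define
\[ \cP=\cF^\natural|_{A^\times\times E}\,[\,|n|-km\,],\qquad
\mu=\Psi\bigl(\cP\otimes\cL(\lambda\langle h,\gamma-1\rangle)\bigr)[m]. \]
We regard $\mu$ as a complex on the space of
$(\gamma,f,h)\in A^\times\times E\times(A\setminus0)$. Write $f_i\mid h$ if
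$h\in f_iE_{N-n_i}$, and let
\[ \cC=\{(1,f,h): h\ne0,\ f_i\mid h\text{ for all }i\}. \]
Up to scalars, each $h$ has only finitely many such divisors.

\begin{lemma}\label{support}
The complexes $\cP$ and $\mu$ lie in perverse degrees $O(1)$, and $\mu$ is supported
on $\cC$. If $g$ is a function of $\gamma$ with $dg=\langle h,d\gamma/\gamma\rangle$ at
a point, then $\cP$ is locally acyclic relative to $g$ there unless $f_i\mid h$ for
all $i$.
\end{lemma}

\begin{proof}
Consider $\alpha(s,\gamma,f)=s\cdot(\gamma,f)$, from $(A^\times)^k\times A^\times\times E$
to $A^\times\times A^k$. Up to a shift and a lisse twist, $\alpha^*\cF^\natural$ is
the pullback of $\cP$. At $s=1$ the covectors pulled back by $\alpha$ are
\[ \Bigl\langle\zeta,\ d\gamma/\gamma-\sum_ie_i\,ds_i\Bigr\rangle
+\sum_i\langle\xi_i,\ f_i\,ds_i+df_i\rangle. \]
This equals $\langle h,d\gamma/\gamma\rangle$ exactly when $\zeta=h$,
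$\xi_i\in E_{N-n_i}$ and $f_i\xi_i=e_ih$. The last equation is an identity of
polynomials, because $\deg f_i\xi_i<m$. Taking $h=0$ shows that $\alpha$ is smooth,
which gives the perverse degrees. For general $h$ we see that $(\alpha,g)$ is smooth
unless every $f_i$ divides $h$. This gives the local acyclicity. It also gives the support of
$\mu$, by Lemma~\ref{nonstat}, since the derivative in $h$ forces $\gamma=1$.
\end{proof}

For a point of $\cC$, put $f_i^S=h/f_i$ if $i\in S$, and $f_i^S=f_i$ otherwise. This
defines an isomorphism $\cC\cong\cC^S$, and $\Pi^S(f^S)=\Pi(f)$.

\begin{lemma}\label{poisson}
This isomorphism identifies $\mu$ with $\mu^S$.
\end{lemma}

\begin{proof}
For $i\in S$, replace the variable $f_i$ by $(u_i,\xi_i)\in A\times E_{N-n_i}$. For
$i\notin S$, put $u_i=f_i$. Consider
\[ \cB=\cF^\natural(\gamma,u)\otimes
\cL\Bigl(\lambda\langle h,\gamma-1\rangle+\lambda\sum_{i\in S}e_i\langle u_i,\xi_i\rangle\Bigr). \]
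With a suitable shift of $\cB$, its pushforward along $\xi$ is the complex defining $\mu$,
extended by zero from $u_i\in E_{n_i}$, and its pushforward along $(u_i)_{i\in S}$ is the
complex defining $\mu^S$.

Let $s\in A^\times$ act by $(\gamma,u_i)\mapsto(s^{-e_i}\gamma,su_i)$. The derivative
of the phase is $e_i(u_i\xi_i-h\gamma)$. Using also the derivatives in $h$ and $\xi$,
we see that $\Psi\cB$ is supported where $\gamma=1$, $u_i\in E_{n_i}$ and
$u_i\xi_i=h$. Both projections embed this locus when $h\ne0$. It remains to check that
$\Psi$ commutes with them.

Suppose $\xi$ goes to infinity in a direction with $\bar\xi_i\ne0$, over a point with
$u_i\in E_{n_i}\setminus0$. Then $u_i\bar\xi_i\ne0$ in $A$, and
Lemma~\ref{nonstat} applies to the group action. Suppose $u$ goes to infinity in a
direction with $\bar u_i\ne0$, over a point with $\xi_i\ne0$. If
$\bar u_i\in E_{n_i}$ the same argument applies. Otherwise
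$\langle\bar u_i,\xi_i\rangle$ has nonzero derivative in $\xi_i$.
\end{proof}

Let $Z_0$ be a nonempty set of ordinary points. Consider the variety of
$(c,\gamma,f,h)\in\Gm\times A^\times\times E\times A$ such that, at each $y\in Z_0$, the
$f_i$ are nonzero and $c\gamma W\Pi(f)=1$. On it, $c$ is a regular function of
$(\gamma,f)$. For a Kummer sheaf $\cK$, define on this variety times $\Gm$
\begin{equation}\label{model}
\cA_n=\bigotimes_{y\in Z\setminus Z_0}\cF_y(c\gamma(y),f(y))\otimes
\cL(\lambda\langle h,\gamma-1\rangle)\otimes\cK(\lambda)
\,\bigl[\,|n|+m-k|Z\setminus Z_0|\,\bigr].
\end{equation}
By a \emph{Kummer twist} we mean tensoring with a product of Kummer sheaves pulled back
by invertible functions.

\begin{lemma}\label{ordinary}
On the open set where $h$ and the $f_i$ have no zero in $Z_0$, the complex $\mu$ is a
Kummer twist of $\Psi\cA_n$ for some $\cK$, extended by zero. In particular, at points
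of its support in this set, $W\Pi(f)$ is constant on $Z_0$.
\end{lemma}

\begin{proof}
For $y\in Z_0$, let $S_y$ be the set in (O), and put $\varphi_y=cW(y)\Pi(f(y))$.
Use Fourier inversion and rescale the dual variables. Up to Kummer twists, $\cF_y(c\gamma(y),f(y))$
is then the $!$-pushforward of
\[ \cL\Bigl(-\frac{\lambda}{Q'(y)}\sum_{i\in S_y}e_i\alpha_{y,i}\Bigr)[k+|S_y|]
\quad\text{from}\quad
\Bigl\{\alpha_y\in\Gm^{S_y}:\ \gamma(y)\varphi_y=\prod_{i\in S_y}\alpha_{y,i}^{e_i}\Bigr\}. \]
Scale $\alpha_{y,i}$ by $s$ and $\gamma(y)$ by $s^{e_i}$. The derivative of the total
phase is $e_i(h(y)\gamma(y)-\alpha_{y,i})/Q'(y)$. So $\Psi$ commutes with pushforward
along the $\alpha_{y,i}$, and before this pushforward it is supported on
$\alpha_{y,i}=h(y)\gamma(y)\ne0$. There the equations determine $c$, so the
pushforward along $c$ is a closed immersion.

Now use the equations to eliminate $\gamma(y)$. The phase at $y$ becomes $1/Q'(y)$ times
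\[ h(y)\Bigl(\varphi_y^{-1}\prod_i\alpha_{y,i}^{e_i}-1\Bigr)-\sum_ie_i\alpha_{y,i}. \]
Its critical point is $\alpha_{y,i}=h(y)/\varphi_y$, and its critical value is
$h(y)(\varphi_y^{-1}-1)$. The Hessian is a unit times the matrix
\begin{equation}\label{hessian}
(e_ie_j-\delta_{ij}e_i)_{i,j\in S_y},
\end{equation}
whose determinant is $\prod_{i\in S_y}(-e_i)\ne0$ because $S_y$ is balanced. Apply
Lemma~\ref{morse}.
\end{proof}

\section{Vanishing of cohomology}\label{s-van}

Perversity gives $H^j_c(\cC,\mu)=0$ for $j>m+O(1)$. We will improve this by a fixed
multiple of $m$. Call a set \emph{thin} if its dimension is at most
$(1-\frac{\eta}{2k})m+O(1)$. If a locally closed set meets the support of $\mu$ in a
thin set, then by perversity its compactly supported cohomology with coefficients in
$\mu$ vanishes above degree $(1-\frac\eta{2k})m+O(1)$.

Let $\cD\subset\cC$ be the \emph{diagonal}, the closed set where $W\Pi(f)$ is a constant
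function of $t$.

\begin{lemma}\label{offdiagonal}
The part of the support of $\mu$ outside $\cD$ is thin.
\end{lemma}

\begin{proof}
If $h$ has fewer than $(1-\eta)m$ simple roots outside $Z\cup\{\infty\}$, then it has
at most $(1-\eta/2)m$ distinct roots there. Such points form a thin set. At any other
point, the remaining roots of $h$ have total multiplicity at most $\eta m$. By
Lemma~\ref{ordinary}, $\varphi=W\Pi(f)$ then takes a single nonzero value on the set
$Z_0$ of ordinary points where $h\ne0$, and $|Z_0|>m/2$.

Call a simple root of $h$ outside $Z\cup\{\infty\}$ \emph{active} if it is a zero or
pole of $\varphi$. Suppose there are fewer than $\eta m$ active roots. Then $\varphi$
has $O(\eta m)$ zeros and poles away from $w$, counted with multiplicity. So it has degree
$O(\eta m)<m/2$, and is constant.

Otherwise choose $\lceil\eta m\rceil$ active roots $y_j$. Fix the other roots of $h$
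and all the multiplicities. Then $\prod_j(t-y_j)^{\ord_{y_j}\varphi}$ has degree
$O(\eta m)$, and its values on $Z_0$ are determined up to a common scalar. This
determines the function, and hence the set $\{y_j\}$. So these points form a set of
dimension at most $(1-\eta)m+O(1)$.
\end{proof}

Next we study $\cD$ with $f$ fixed. Put $z=z_\emptyset$, and fix $f$ with $W\Pi(f)$
constant. Let $\Sigma$ consist of $\infty$, the points of $Z$ and the roots of the
$f_i$, with $z$ removed. Given integers $o_y\ge\max_i\ord_yf_i$ for $y\in\Sigma$, put
\[ X=\{h\in E_N:\ord_yh=o_y\text{ for all }y\in\Sigma\},\qquad
l=N-\sum_{y\in\Sigma}o_y. \]
Call $y\in\Sigma$ \emph{good} in two cases: if $y$ is ordinary and $o_y=0$, or if
$y\notin Z\cup\{\infty\}$ and $\ord_yf_i\in\{0,o_y\}$ for all $i$. Call it \emph{bad}
otherwise.

\begin{lemma}\label{fiber}
Suppose that $\sum_{y\text{ bad}}o_y+\sum_i\ord_zf_i\le2\eta m$. Then
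$H^j_c(\{(1,f)\}\times X,\mu)=0$ for $j>l-m+O(\eta m)$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the set of good ordinary points. Then $|Z\setminus Z_0|=O(\eta m)$. Also
$\nu=-\ord_w\Pi(f)=O(\eta m)$. By Lemma~\ref{ordinary} we may work with $\Psi\cA_n$,
up to a Kummer twist.

\emph{Step 1: removing the good roots.} For a good $y\notin Z$, the set
$S_y=\{i:f_i(y)=0\}$ is balanced, since $W\Pi(f)$ is constant. We use \'etale
coordinates near $f$ given by
\[ f_i=b_i\prod_{y:\,i\in S_y}u_{y,i}, \]
where $u_{y,i}$ is monic of degree $o_y$ and near $(t-y)^{o_y}$. Here $b_i\in E_{n_i'}$
with $n_i'=O(\eta m)$. Put $U=\prod u_{y,i}^{e_i}\in A^\times$, $\gamma'=\gamma U$ and
$h'=h/U$. By equivariance, $\cA_n$ is a Kummer twist of
\[ \cA_{n'}(c,\gamma',b,h')\otimes\cL(-\lambda\langle h',U-1\rangle)\,[\,|n|-|n'|\,]. \]
On an \'etale neighborhood of $X$ in $A$, the polynomial $h'$ has a monic factor $d_y$
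near $(t-y)^{o_y}$. The function $\langle h',U-1\rangle$ vanishes to second order
along $u_{y,i}=d_y$, because $\langle g,1\rangle=0$ for $g\in E_N$. For the same reason
its Hessian has no terms involving two different points $y$. The block at $y$ is the
tensor product of \eqref{hessian} with the form
$(g,g')\mapsto\langle h',gg'/d_y^2\rangle$ on $E_{o_y-1}$. On $X$ this form is
$-\operatorname{Res}_y\,gg'h\,dt/((t-y)^{2o_y}Q)$, which is nondegenerate because
$\ord_yh=o_y$.

Let $\cN$ be the complex on $A$ obtained from $\Psi\cA_{n'}$ by fixing $\gamma=1$ and
fixing $c$ and $b$ at their values for $f$. By Lemma~\ref{morse}, $\mu|_X$ is a Kummer
twist of $\cN|_X$.

\emph{Step 2: separating the point $z$.} Translate so that $z=0$. Take further \'etale
coordinates $b_i=b_i'b_i''$, with $b_i''$ monic and near $t^{v_i}$, where
$v_i=\ord_0f_i$. Write
\[ t^{-\nu_\emptyset}W\Pi(b')=F'/G',\qquad t^{\nu_\emptyset}\Pi(b'')=F''/G'', \]
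placing each factor in the numerator or denominator according to the sign of its
exponent. All four polynomials have degree $O(\eta m)$. The polynomials $F''$ and $G''$
are monic of the same degree $s$, and both equal $t^s$ at the base point. We shrink our
neighborhood so that $tF''G''$ is prime to $F'G'Q/t$.

Put $\vartheta=c\gamma(0)F'(0)/G'(0)$. Let $\gamma_2\in A^\times$ equal $\vartheta$ at $0$
and $G''/F''$ at the other points of $Z$. Put $\gamma_1=\gamma/\gamma_2$ and
$\tilde h=h\gamma_1$. Then $\gamma_1^{-1}=cF'/G'$ on $Z_0\cup\{0\}$. As coordinates we may
take $\tilde h$ together with the two groups
\[ Y_1=\bigl(c,\ b',\ \gamma_1|_{Z\setminus(Z_0\cup\{0\})}\bigr),\qquad
Y_2=(\vartheta,\ b''), \]
each of dimension $O(\eta m)$. At the base point $\gamma_1=\gamma_2=1$ and $\tilde h=h$. By
equivariance, up to a Kummer twist the factors of \eqref{model} with $y\ne0$ depend only
on $Y_1$, and the factor at $0$ depends only on $Y_2$. By (V), the latter is a shift of
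the constant sheaf on the set where all $b_i''(0)\ne0$, extended by zero. If
$\nu_\emptyset=0$ there is the further condition $\vartheta\Pi(b''(0))\ne1$.

The phase is $g_1+g_2$, where $g_1=\langle\tilde h,1-\gamma_1^{-1}\rangle$ and
$g_2=\langle\tilde h,\gamma_2-1\rangle$. Let $Q_1=\prod(t-y)$ over
$y\in Z\setminus(Z_0\cup\{0\})$, and put $G_1=Q_1G'$. For $\tilde h=G_1g$ we have
$g_1=\langle Q_1(G'-cF')g,1\rangle$. So there is an integer $D_0=O(\eta m)$, larger than
$\deg G_1$, such that $g_1$ depends only on $Y_1$ and on the class of $\tilde h$ in
$A/G_1E_{m-D_0}$.

For $g_2$, write $t\tilde h/Q\equiv\sum_{j=0}^s\xi_jt^j\bmod tF''$ and
$G''/F''=1+\sum_{j\ge1}c_jt^{-j}$. The residue theorem gives
\[ g_2=\xi_0(\vartheta-1)-\sum_{j=1}^s\xi_jc_j. \]
The linear map sending $\tilde h$ to its class and to $\xi$,
\begin{equation}\label{proj}
A\longrightarrow(A/G_1E_{m-D_0})\times\Aff^{s+1},
\end{equation}
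is surjective, since $G_1$ is prime to $tF''$ and $m-D_0\ge s$. Thus, up to a Kummer twist,
$\cA_{n'}$ is a smooth pullback from a variety of dimension $O(\eta m)$. Its coordinates are
$Y_1$, the class of $\tilde h$, $Y_2$ and $\xi$. It follows that $\cN$ is pulled back
along \eqref{proj}, and that it lies in degrees at most $-m+O(\eta m)$.

\emph{Step 3: local vanishing.} We claim that the complex from which $\cN$ is pulled
back has zero compactly supported cohomology on each copy of $\Aff^{s+1}$. The formulas
for $g_2$ and for the factor at $0$ make sense for all monic $b''$ and all
$\vartheta\in\Aff^1$, so we may use Lemma~\ref{braden}.

If $s>0$, then some $v_i>0$, so the factor at $0$ vanishes at $b''=(t^{v_i})_i$.
Give the coefficient of $t^{v_i-j}$ in $b_i''$ weight $j$, give $\xi_j$ weight $-j$, and
give the other variables weight $0$. Then $c_j$ has weight $j$, so $g_2$ is invariant.
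The factor at $0$ is equivariant, because $\Pi(b''(0))$ has weight $-\nu_\emptyset$.
So the cohomology along $\xi_1,\dots,\xi_s$ vanishes.

If $s=0$, then $\nu_\emptyset=0$, and the factor at $0$ is supported on
$\vartheta\ne1$. Give $\vartheta-1$ weight $1$ and $\xi_0$ weight $-1$. Then the
cohomology along $\xi_0$ vanishes. This proves the claim.

\emph{Step 4: the hyperplane arrangement.} Put $J=\prod(t-y)^{o_y}$ over the finite
$y\in\Sigma$. Then $X$ is the complement in $L=JE_l$ of the hyperplanes
$\phi_y=0$, $y\in\Sigma$. Here $\phi_y(Jg)=g(y)$ for finite $y$, and $\phi_\infty(Jg)$ is
the coefficient of $t^l$ in $g$. Every invertible function on $X$ is a constant times a monomial in the
$\phi_y$. Hence
\[ \mu|_X\cong\cN\otimes\bigotimes_{y\in\Sigma}\cK_y(\phi_y) \]
for some Kummer sheaves $\cK_y$. We may assume that $l_0=l-D_0-s$ is at least $2$, since otherwise
the lemma follows from $\dim X=l+1$. Put
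\[ L_1=JG_1E_{l-D_0},\qquad L_0=JG_1t^{s+1}E_{l_0-1}. \]
The map \eqref{proj} kills $L_0$ and sends $L_1$ onto $0\times\Aff^{s+1}$. Let $\Sigma_1$
be the set of finite $y\in\Sigma$ with $G_1(y)\ne0$. For $y\notin\Sigma_1$, the form $\phi_y$
vanishes on $L_1$. Any $l_0$ or fewer of the $\phi_y$ with $y\in\Sigma_1$ are independent on
the $l_0$-dimensional space $L_0$.

Suppose first that $\cK_{y_0}$ is nontrivial for some $y_0\in\Sigma_1$. On a coset of
$L_0$, the complex $\cN$ is constant. In the projective closure of the coset, the
hyperplanes $\phi_y=0$ ($y\in\Sigma_1$) and the hyperplane at infinity have normal
crossings outside a finite set. Extend the Kummer product by zero to the affine space
$\phi_{y_0}\ne0$ in this closure. Its $!$- and $*$-extensions across $\phi_{y_0}=0$ agree
outside that finite set. By Artin vanishing, the stalks and the cohomology of the
$*$-extension lie in degrees at most $l_0$. So the cohomology of the $!$-extension lies in
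degrees at most $l_0+1$. As $\dim L/L_0=O(\eta m)$, the lemma follows.

Suppose instead that $\cK_y$ is trivial for all $y\in\Sigma_1$. Let $\cN'$ be the tensor
product of $\cN$ with the remaining $\cK_y(\phi_y)$, each extended by zero to $L$. For
$I\subset\Sigma_1$, let $L^I\subset L$ be the common kernel of the $\phi_y$, $y\in I$.
Inclusion--exclusion gives a spectral sequence
\[ \bigoplus_{|I|=i}H^j_c(L^I,\cN')\ \Longrightarrow\ H_c^{i+j}(X,\mu). \]
If $|I|\le l_0$, then $L^I\cap L_1$ still maps onto $0\times\Aff^{s+1}$, and the term
vanishes by Step~3. If $|I|>l$, then $L^I=0$, where $\cN'$ vanishes. In the remaining
cases $\dim L^I=O(\eta m)$, so $i+j\le l-m+O(\eta m)$.
\end{proof}

\begin{prop}\label{vanishing}
If $\eta$ is small enough in terms of $e$, then $H^j_c(\cC,\mu)=0$ for
$j>(1-\frac\eta{2k})m+O(1)$.
\end{prop}

\begin{proof}
By Lemma~\ref{offdiagonal} it suffices to treat $\cD$. At a point of $\cD$, call a root
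$y\notin Z\cup\{\infty\}$ of $h$ \emph{pure} if $\ord_yf_i\in\{0,\ord_yh\}$ for all $i$,
and \emph{mixed} otherwise. A mixed root is multiple. The \emph{color} of a pure root
is the balanced set $\{i:f_i(y)=0\}$. Such a root $y$ is pure of color $S$ exactly when no
$f_i^S$ vanishes at $y$.

First stratify $\cD$ by the upper semicontinuous functions
\[ \ord_{z_S}f_i^S\quad(S\in\Bal,\ 1\le i\le k),\qquad
\ord_yh\quad\bigl(y\in(Z\cup\{\infty\})\setminus\{z_S\}_{S\in\Bal}\bigr). \]
Under specialization within a stratum, a root can enter $Z\cup\{\infty\}$ only if it is
pure of some color $S$ and goes to $z_S$. Also, a mixed root cannot become pure. So the total
multiplicity of the mixed roots is upper semicontinuous, and we stratify further by it.
On the new strata a pure root cannot become mixed. Therefore
\[ l_S=\ord_{z_S}h+(\text{total multiplicity of the pure roots of color }S) \]
is locally constant. Let $Y$ be a piece on which the $l_S$ are constant too. By excision,
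it suffices to prove the bound for each such $Y$.

Let $\beta$ be the sum of the orders displayed above and of the total mixed multiplicity.
Then $h$ has at most $N-\beta/2k$ distinct roots outside $Z\cup\{\infty\}$. So $Y$ is
thin if $\beta>\eta m$. Otherwise $\sum_Sl_S\ge N-\beta$, and we can choose $S$ with
$l_S\ge2^{-k-1}m$. By Lemma~\ref{poisson} we may pass to the transformed data, and so
assume $S=\emptyset$. The closed subset of $Y$ where
$\sum_{S'\ne\emptyset}\ord_{z_{S'}}h>\eta m$ is thin. Let $Y'$ be its complement.

All the conditions defining $Y'$ in $\cC$ depend only on $f$ and on the orders of $h$ at
the points of $\Sigma$. So the fiber of $Y'$ over $f$ is stratified by sets $X\cap\cC$, with
$X$ as in Lemma~\ref{fiber} and $l=l_\emptyset$. Recall that $\mu$ vanishes off $\cC$.
The tuples $f$ that occur have at most $N-l$ distinct roots outside $Z$, so they form a set of
dimension at most $N-l+k$. By the Leray spectral sequence, $H^j_c(Y',\mu)=0$ for
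\[ j>2(m-l)+(l-m)+O(\eta m)=m-l+O(\eta m). \]
For small $\eta$ this suffices.
\end{proof}

We fix such an $\eta$. To pass to trace functions, define, for a complex $K$ on $A^\times$,
\[ \mathbf m(K)=\Psi\bigl(K\otimes\cL(\lambda\langle h,\gamma-1\rangle)\bigr)[m]
\qquad\text{on }A^\times\times A. \]

\begin{lemma}\label{stalk}
We have $R\Gamma_c(A^\times\times A,\mathbf m(K))\cong K_1\otimes R\Gamma_c(\Gm)[1-m]$, where
$K_1$ is the stalk at $1$. If $K$ has lisse cohomology sheaves, then $\mathbf m(K)$
vanishes where $h\ne0$.
\end{lemma}

\begin{proof}
The second claim follows from Lemma~\ref{nonstat}, using the derivative in $\gamma$. The
derivative in $h$ shows that $\Psi$ commutes with pushforward along $\gamma$. That
pushforward gives $\Psi(\widehat K(\lambda h))$, where $\widehat K$ is the Fourier transform
of $K$ centered at $1$. The complex $Rj_*\widehat K(\lambda h)$ is equivariant for the
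scaling of $(h,\varepsilon)$. So its compactly supported cohomology equals its costalk at
the origin, by the case $V^+=0$ of Braden's theorem. This costalk is zero. Excision
now identifies the left side with $R\Gamma_c(A\times\Gm,\widehat K(\lambda h))[1]$.
Finally $R\Gamma_c(A,\widehat K)=K_1[-m]$.
\end{proof}

From now on, constants in $\ll$ may depend on $e$ and $m$, but not on $q$. Constants in
exponents still depend only on $e$. We use quantitative sheaf theory
\cite[\S\S6--7]{QST}. Kummer and Artin--Schreier sheaves have bounded complexity. The six
operations, perverse truncation and passage to composition factors preserve bounded
complexity. Complexity bounds both Betti numbers and the error in Deligne's orthogonality
relations.

\begin{theo}\label{trace}
There is $\delta>0$, depending only on $e$, with the following property. Suppose that $Q$
and $\cF$ are defined over $\F_q$, and that $\cF$ has weights at most $O(1)$ and complexity
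bounded in terms of $e$ and $m$. Write the trace function of $\cF$ as $q^{-km/2}\Phi$, and put
\[ \Theta(\gamma)=q^{-|n|/2}\sum_{c\in\F_q^\times}\ \sum_{f\in E(\F_q)}\Phi(c\gamma,f). \]
Let $\Theta_0$ be any linear combination of $O(1)$ characters of $A^\times(\F_q)$. Then
\[ (\Theta-\Theta_0)(1)\ll q^{-\delta m}+\|\Theta-\Theta_0\|, \]
where $\|\cdot\|$ is the root mean square on $A^\times(\F_q)$.
\end{theo}

\begin{proof}
Let $K$ be the $!$-pushforward of $\cP$ to $A^\times$, twisted to have trace function
$\pm\Theta$. Its weights are at most $O(1)$. Because of the average over $c$, locally on
$\prod\mathbb P(E_{n_i})$ the complex $\cP$ is an exterior product with a Kummer sheaf on the
torus of scalars. As $\prod\mathbb P(E_{n_i})$ is proper, this pushforward commutes with
$\Psi$ and with vanishing cycles.

Let $g$ be a smooth function on an open subset of $A^\times$. By Lemma~\ref{support}, the
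support of the vanishing cycles of $\cP$ has fibers of dimension at most $k$ over $A^\times$.
So those of $K$ lie in perverse degrees $O(1)$. Vanishing cycles are perverse exact. Hence
there is $C=O(1)$ such that, for $j>C$, the sheaf ${}^p\cH^jK$ is locally acyclic relative to
every such $g$. Weak singular support equals singular support
\cite{Beil}, \cite[\S1.5]{Barrett}. So these sheaves have singular support in the zero
section, and are lisse. Put $K'={}^p\tau_{\le C}K$ and $K''={}^p\tau_{>C}K$.

By Lemma~\ref{stalk}, $\mathbf m(K')=\mathbf m(K)$ where $h\ne0$. Its compactly supported
cohomology there is $H^*_c(\cC,\mu)$. Over $h=0$ it is supported at the single point
$\gamma=1$, in degrees at most $O(1)$. Proposition~\ref{vanishing} and Lemma~\ref{stalk}
now show that $K'_1$ lies in degrees at most $-\eta m/2k+O(1)$. The weights of $K'$ are at
most $O(1)$ \cite[5.4.1]{BBD}. So its trace function $\Theta'$ satisfies
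\[ \Theta'(1)\ll q^{-\eta m/4k+O(1)},\qquad \|\Theta'\|\ll q^{-m/2+O(1)}, \]
the second bound coming from the perverse support condition.

Fix signs so that $\Theta-\Theta'$ is the trace function of $K''$, up to sign. Then
$\Theta-\Theta'-\Theta_0$ is a linear combination of boundedly many trace functions of
geometrically irreducible, pairwise geometrically nonisomorphic lisse sheaves of weight $0$.
These functions are bounded, and orthonormal up to an error $\ll q^{-1/2}$. So for large $q$
the supremum of the combination is $\ll$ its norm. For bounded $q$ this is trivial.
\end{proof}

\section{Zeta integrals}\label{s-zeta}

Keep $e$, with $q$ prime to $2e_1\cdots e_k$, and let $d=\deg P$ be large in terms of $e$.
The letter $\delta$ denotes a positive constant depending only on $e$, which may decrease.
We assume throughout that $q$ is large in terms of the degrees of all the moduli that occur.

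Let $w$ be the infinite place of $\F_q[T]$, and let $\varpi$ be the idele $1/T$ at $w$.
We identify Dirichlet characters with idele class characters that are trivial on $\varpi$.
Fix characters $\rho_1,\dots,\rho_k$ modulo $P$ such that
\begin{equation}\label{rho}
\prod_{i\in S}\rho_i=1\qquad\text{for all }S\in\Bal.
\end{equation}
All estimates are uniform in the $\rho_i$. Put $\chi_i=\chi^{e_i}\rho_i$. Call $\chi$
\emph{degenerate} if some $\chi_i$ is trivial.

\begin{defi}
A \emph{configuration} $\Phi$ consists of a finite set $V$ of places, made up of $P$, $w$ and
places of degree one, and of functions $\Phi_v$ on $k_v^\times\times k_v^k$ for $v\in V$.
Here $k_v$ is the residue field, of order $|v|$. We require that
\[ \Phi_v(\gamma\Pi(s)^{-1},su)=\Phi_v(\gamma,u)\prod_i\bar\rho_{i,v}(s_i)
\qquad\text{for }s\in(k_v^\times)^k. \]
We put $m=\sum_{v\in V}\deg v$ and $N=m-2$.
\end{defi}

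Let $\chi$ run over the idele class characters that are trivial on $\varpi$, unramified
outside $V$, and at most tamely ramified in $V$. For $v\in V$ put
\[ Z_v(\Phi_v,\chi)=\avg_{\gamma\in k_v^\times}\int_{\mathcal O_v^k}
\Phi_v(\gamma,u)\chi(\gamma)\prod_i\chi_i(u_i)|u_i|^{1/2}x_i^{\deg v\cdot\ord_vu_i}\,d^\times u, \]
where $\mathcal O_v^\times$ has volume $1$. For $v\notin V$, let $Z_v$ be the Euler factor
$\prod_i(1-|v|^{-1/2}\chi_i(v)x_i^{\deg v})^{-1}$. Put
\[ Z(\Phi,\chi)=\prod_vZ_v,\qquad M(\Phi)=(q-1)\sum_{\chi\text{ nondegenerate}}Z(\Phi,\chi). \]
A superscript $S$ now means that each $\Phi_v$ is replaced by its unitary Fourier transform
$\Phi_v^S$, with kernel $\psi(\operatorname{Tr}\sum_{i\in S}e_iu_i\xi_i)$, and that $e_i$,
$\rho_i$, $x_i$ are replaced by $-e_i$, $\bar\rho_i$, $x_i^{-1}$ for $i\in S$. We write
$x_S=\prod_{i\in S}x_i$.

Tate's local functional equation says that $Z_v^S=Z_v\prod_{i\in S}\Gamma_{v,i}$, where
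\begin{equation}\label{gamma}
\Gamma_{v,i}=\begin{cases}
|v|^{-1/2}\sum_{u\in k_v^\times}\bar\chi_i(u)\psi(\operatorname{Tr}e_iu)
&\text{if $\chi_i$ is ramified at $v$},\\[4pt]
X^{-1}\dfrac{1-|v|^{-1/2}X}{1-|v|^{-1/2}X^{-1}},\quad X=\chi_i(v)x_i^{\deg v},&\text{otherwise.}
\end{cases}
\end{equation}

Choose a coordinate $t$ on $\mathbb P^1$ whose pole is a rational place $\infty\notin V$, and
let $Q(t)$ cut out $V$. Then $A(\F_q)=\prod_{v\in V}k_v$, and the characters $\chi$ are
identified with the characters of $A^\times(\F_q)/\F_q^\times$. Every idele is the product of a rational
function, a power of the uniformizer at $\infty$, and a unit. So, with $\Phi=\prod\Phi_v$,
the coefficient of $x^n$ in $Z(\Phi,\chi)$ is
\begin{equation}\label{coeff}
\frac{\prod_i\chi_i(\infty)^{n_i}}{q^{|n|/2}(q-1)^k}\
\avg_{\gamma\in A^\times(\F_q)}\chi(\gamma)\sum_{f\in E(\F_q)}\Phi(\gamma,f).
\end{equation}
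Suppose $\chi$ is nondegenerate. By equivariance, any $A^\times$-invariant distribution of $f_i$
contributes zero. So we may allow $f_i=0$, and the coefficient vanishes if some $n_i>N$.
Poisson summation on $E_{n_i}\subset A$ then gives
\begin{equation}\label{fe}
Z(\Phi,\chi)=x_S^N\,Z^S(\Phi,\chi)\qquad(S\in\Bal).
\end{equation}
By Weil's theorem, $\prod_{v\notin V}Z_v\ll1$ on $\T$ for such $\chi$.

Let $\mathbf u_v$ be the function $\prod_i\bar\rho_{i,v}(u_i)$, extended by zero from
$u\in(k_v^\times)^k$. Let $\mathbf d_v$ be its product with the indicator function of
$\gamma\Pi(u)=1$. Then
\[ Z_v(\mathbf u_v,\chi)=\mathbf 1_{\chi\text{ unramified at }v},\qquad
Z_v(\mathbf d_v,\chi)=\frac1{|v|-1}. \]
The \emph{basic} configuration $\Phi_0$ has $V=\{P,w\}$, $\Phi_P=\mathbf d_P$ and
$\Phi_w=\mathbf u_w$. Thus $M(\Phi_0)$ is the average of
$\prod_i\Lambda(x_i,\chi^{e_i}\rho_i)$ over even $\chi$ modulo $P$, with the degenerate terms
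omitted.

For a rational place $z\notin V$, let $T_{S,z}$ add $z$ to a configuration, with the function
$\Phi_z$ for which $\Phi_z^S$ is the function $\mathbf d_z$ formed from $e^S$. Call a
configuration \emph{standard} if it arises from $\Phi_0$ by such operations. We let $T_{S,z}$
act on functions of configurations by composition. Adding $z$ with $\Phi_z=1$ does not change
$M$.

We now define the expected value of $M(\Phi)$. For each place $v$, let $B_v$ be obtained from
$Z_v$ by summing over the allowed restrictions of $\chi_v$ to $\mathcal O_v^\times$, and then
averaging the value of $\chi_v$ at a uniformizer over the unit circle. At $w$ we omit this
average and set $\chi_w(\varpi)=1$. Put
\[ D^S(\Phi)=x_S^N\prod_vB_v^S,\qquad
\cE(\Phi)=\Delta\cdot\Bigl(M(\Phi)-\sum_{S\in\Bal}D^S(\Phi)\Bigr),\qquad
\Delta=\prod_{i<j}(1-x_ix_j)(x_i-x_j). \]
Let $\cR$ be the ring of functions, depending on $q$, that are holomorphic and $\ll1$ on the
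region $q^{-1/7k}\le|x_i|\le q^{1/7k}$. The coefficient of $x^j$ in such a function is
$\ll q^{-|j|/7k}$, where $|j|=\sum|j_i|$.

\begin{lemma}\label{decay}
If $\Phi$ is standard, then $\Delta D^S(\Phi)\in q^{O(1)}x_S^N\cR$.
\end{lemma}

\begin{proof}
We may take $S=\emptyset$, since the argument applies equally to the transformed data. For
$v\notin V$, the series $B_v$ has no linear terms in the variables $x_i^{\deg v}$. Its quadratic
terms come from the pairs with $e_i+e_j=0$. On our region, therefore,
\[ B_v\prod_{i<j,\ e_i+e_j=0}\bigl(1-|v|^{-1}(x_ix_j)^{\deg v}\bigr)=1+O(|v|^{-15/14}). \]
So $\prod_{v\notin V}B_v$ is an element of $\cR$ divided by $\prod(1-x_ix_j)$ over these pairs.
For $v\in V\setminus\{w\}$, $B_v$ is an average over $|v|-1$ characters of a product of at most
$k$ factors \eqref{gamma} or their inverses. For all but $O(1)$ characters this product has modulus
one, and for the others it is $O(|v|^{1/7})$. Thus $B_v\in\cR$. Finally $B_w\in q^{O(1)}\cR$.
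\end{proof}

\begin{lemma}\label{corner}
For each $R$ there is $n_0$, depending only on $e$, $d$ and $R$, with the following property.
If $\Phi$ is standard and $\Phi^S_z=\mathbf d_z$ at $n_0$ or more rational places, then the
coefficients of $x^j$ in $x_S^{-N}\cE(\Phi)$ with $|j|\le R$ are $\ll q^{-d}$.
\end{lemma}

\begin{proof}
By \eqref{fe} we may pass to the transformed data and take $S=\emptyset$. Since $N\ge n_0$,
Lemma~\ref{decay} disposes of the terms $D^{S'}$ with $S'\ne\emptyset$. We compare $M(\Phi)$ and
$\prod_vB_v$ as power series, in degrees at most $R+O(1)$.

There are $\ll1$ degenerate characters. Including them in $M(\Phi)$ changes these coefficients by
$\ll q^{R+O(1)-n_0}$. We may therefore sum over all $\chi$. By orthogonality, this restricts the
integral to those $\gamma$ and those $k$-tuples of ideles $u$ for which
\[ \gamma\Pi(u)\in\varphi\,\varpi^{\Z}U\quad\text{for some }\varphi\in\F_q(T)^\times. \]
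Here $U$ is the group of unit ideles congruent to $1$ at each place of $V$, and $\varphi$ is unique.
The part with $\varphi=1$ is exactly $\prod_vB_v$. In the degrees considered, $\varphi$ has degree
$O(R+1)$, and it takes the value $1$ at $n_0$ places. For large $n_0$ this forces $\varphi=1$.
\end{proof}

For a rational place $z\notin V$, let $B^S_z$ be the unramified factor defined above. Put
\[ \nabla_{S,z}=1-x_S^{-1}B_z^S\,T_{S,z}. \]

\begin{prop}\label{recurrence}
Let $\Phi$ be standard, and let $z_S$ $(S\in\Bal)$ be distinct rational places outside $V$. Then
on $\T$,
\[ \Bigl(\prod_{S\in\Bal}\nabla_{S,z_S}\Bigr)\cE(\Phi)\ll q^{-\delta d}. \]
\end{prop}

\begin{proof}
Each operator multiplies each $D^{S'}$ by a local factor. The operator $T_{S,z}$ multiplies $D^S$ by
$x_S/B_z^S$, so $\nabla_{S,z}$ kills $D^S$. It remains to treat $M$.

Enlarge $V$ by the places $z_S$, and let $m$ and $t$ refer to the enlarged set. At $z=z_S$, use the
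uniformizer $\varpi_z=t-z$. Write the Euler factor for the transformed data as
$\sum_{\nu\in\Z}b_\nu\,\chi(\varpi_z)^\nu$. Then $b_0=B_z^S$, and $b_\nu\ll q^{-\delta|\nu|}$ on
$\T$. By \eqref{gamma}, the operator $\nabla_{S,z}$ has the effect of replacing $Z_z^S$ by
\[ x_S^{-1}\Bigl(b_0\,Z_z(\mathbf u_z-\mathbf d_z,\chi)
+\sum_{\nu\ne0}b_\nu\,\chi(\varpi_z)^\nu Z_z(\mathbf u_z,\chi)\Bigr), \]
where the functions and integrals are formed from the transformed data.

Expand the product over $S$. By Weil's theorem we may discard the terms with some
$|\nu_S|>\eta m$. What remains is a combination, with bounded coefficients, of sums
\[ (q-1)\sum_{\chi\text{ nondegenerate}}\chi(\mathfrak n)Z(\Phi',\chi),\qquad
\mathfrak n=\prod_S\varpi_{z_S}^{\nu_S}. \]
Here $(\Phi'_{z_S})^S$ is $\mathbf u_{z_S}$ if $\nu_S\ne0$, and $\mathbf u_{z_S}-\mathbf d_{z_S}$ if
$\nu_S=0$. It suffices to bound the coefficient of each $x^n$ with $0\le n_i\le N$.

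Form $W$ from $n$ and the $\nu_S$ as in Section~\ref{s-geom}. Let $\gamma_0\in A^\times(\F_q)$
consist of the leading coefficients of $W$ at the places of $V$, with respect to $\varpi$ at $w$ and
$\varpi_{z_S}$ at $z_S$. The function $q^{-km/2}\Phi'(\gamma_0\gamma,u)$ is, up to sign, the trace
function of a product $\cF$ of local sheaves of bounded complexity. These satisfy (O) and (V), and the
condition on their Kummer sheaves is \eqref{rho}. The factors at the ordinary places have weights at
most $0$. So $\cF$ has weights at most $O(1)$.

Since $\chi(W)=1$, we have $\bar\chi(\gamma_0)=\chi(\mathfrak n)\chi(\infty)^{\sum e_in_i}$. By
\eqref{coeff} and Fourier inversion, the function $\Theta$ of Theorem~\ref{trace} is a constant of
modulus one times
\[ (q-1)^{k+1}\sum_\chi\bar\chi(\gamma)\chi(\mathfrak n)\,[x^n]Z(\Phi',\chi). \]
Let $\Theta_0$ be the part with $\chi$ degenerate. The number of such $\chi$ is bounded in terms of
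$e$ and $m$, which is all that the proof of Theorem~\ref{trace} uses. For the other $\chi$, Weil's
theorem and \eqref{gamma} give $Z(\Phi',\chi)\ll q^{-m+O(1)}$ on $\T$. Hence
$\|\Theta-\Theta_0\|\ll q^{-m/2+O(1)}$ by Parseval's identity. Theorem~\ref{trace} now gives the
required bound, since $m\ge d$.
\end{proof}

\begin{theo}\label{rankone}
On $\T$ we have $\cE(\Phi_0)\ll q^{-\delta d}$.
\end{theo}

\begin{proof}
For $\mathfrak A\subset\Bal$, consider the assertion that
$(\prod_{S\in\mathfrak A}\nabla_{S,z_S})\cE(\Phi)\ll q^{-\delta d}$ for every standard $\Phi$ and all
distinct new rational places $z_S$. It holds for $\mathfrak A=\Bal$. We show that any $S$ can be
removed from $\mathfrak A$, with the same $\delta\le1$.

Put $G=(\prod_{S'\in\mathfrak A\setminus\{S\}}\nabla_{S',z_{S'}})\cE$. Take $n$ further rational places
$y_1,\dots,y_n$. Applying the assertion $n$ times gives
\begin{equation}\label{iterate}
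G(\Phi)-x_S^{-n}\prod_{i=1}^nB_{y_i}^S\cdot G(T_{S,y_1}\cdots T_{S,y_n}\Phi)\ \ll\ q^{-\delta d},
\end{equation}
with a constant that may depend on $n$.

The values of $M$ are polynomials of bounded degree. So by Lemma~\ref{decay} there is $R$,
depending only on $e$ and the degree $m$ of $\Phi$, such that the terms $x^j$ of $G(\Phi)$ with
$|j|>R$ contribute $\ll q^{-d}$ in total.

The second term of \eqref{iterate} is a sum of $O(1)$ products of three factors. The first is a
monomial of degree $O(m)$. The second is an element of $q^{O(1)}\cR$. The third is
$x_S^{-N'}\cE(\Phi')$, where $\Phi'$ is standard of degree $N'+2$ and contains the $n$ new places.
This last factor is $\ll q^{O(1)}$ on $\T$. Up to an error $\ll q^{-d}$, the coefficients of the
product with $|j|\le R$ therefore involve only coefficients of the third factor with $|j|\le R'$,
where $R'$ is independent of $n$. Now choose $n$ by Lemma~\ref{corner} for this $R'$. Then
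\eqref{iterate} shows that the coefficients of $G(\Phi)$ with $|j|\le R$ are $\ll q^{-\delta d}$.

Hence $G(\Phi)\ll q^{-\delta d}$. Repeating this step, we reach $\mathfrak A=\emptyset$.
\end{proof}

\section{Proofs of the main theorems}\label{s-proofs}

We return to the notation of the introduction. The letters $C$ and $\delta$ denote positive constants
depending only on $a_1,\dots,a_k$.

\begin{lemma}\label{mainterm}
The main term $\cM(P,\theta;x)$ is the value at $\tau=q^{-1/2}$ of a function of $(x,\tau)$ that
depends only on $a$, $d$ and the set $\{i:\theta^{a_i}=1\}$. This function is holomorphic, and bounded
by $C^d$, for $|\tau|\le1/C$ and $x$ in a fixed neighborhood of $\T$.
\end{lemma}

\begin{proof}
We have
\[ D(a;x)=H(x,\tau)\,B_P(a;x)^{-1}\prod_{i<j,\ a_i+a_j=0}(1-x_ix_j)^{-1}. \]
Here $H$ is an Euler product whose factor at a prime of degree $n$ is $1+O(|C\tau|^{3n})$. The number
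of such primes is a polynomial in $\tau^{-2}$ of size $O(|\tau|^{-2n})$. So $H$ is holomorphic and
bounded for small complex $\tau$.

Choose one vector from each pair $\pm v$ and call it positive. Put $y_i=x_i$ if $a_i$ is positive,
and $y_i=x_i^{-1}$ otherwise. Let $I_v=\{i:a_i=\pm v\}$ for positive $v$. A symmetric set amounts to a
new choice, for each $v$, of a set $J_v\subset I_v$ of $k_{-v}$ negative indices. Note that
$X_i(1/x)=1/X_i(x)$. After multiplication by $\prod_{a_j\text{ negative}}X_j(y_j)$, the main term becomes
\begin{equation}\label{sym}
\sum_{J=(J_v)}H_J(y,\tau)\prod_v\ \prod_{j\in J_v}\Bigl(X_j(y_j)
\prod_{i\in I_v\setminus J_v}(1-y_i/y_j)^{-1}\Bigr),
\end{equation}
where $H_J$ is $H/B_P$ with its variables permuted. This sum is symmetric in the variables of each
$I_v$, and has at most simple poles along $y_i=y_j$. So it has no poles. The bound follows from
Cauchy's formula on circles of distinct radii.
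\end{proof}

\begin{prop}\label{largeq}
Let $d\ge C$, and let $q$ be a power of an admissible prime that is large in terms of $d$. Then on $\T$,
\[ M(P,\theta;x)-\cM(P,\theta;x)\ll q^{-\delta d}, \]
with a constant depending only on $a$ and $d$.
\end{prop}

\begin{proof}
Choose $b\in\Z^r$ such that each $e_i=a_i\cdot b$ is prime to the characteristic, and such that
$v\cdot b\ne0$ for every nonzero $v=\sum c_ia_i$ with $c_i\in\{0,\pm1\}$. One $b$ serves all but finitely
many admissible primes, so constants depending on $e$ depend only on $a$. A balanced set now satisfies
$\sum_{i\in S}a_i=0$. Also $e_i=\pm e_j$ only if $a_i=\pm a_j$, with the same sign.

Let $\omega$ be uniform in $X(P,\theta)$, and let $\chi$ be a uniform even character. Then
$(\chi^{b_j}\omega_j)_j$ is uniform in $X(P,\theta)$. So $M(P,\theta;x)$ is the average over $\omega$ of
$M(\Phi_0)$, formed with $\rho_i=\omega^{a_i}$. These $\rho_i$ satisfy \eqref{rho}. By
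Theorem~\ref{rankone}, we must average over $\omega$ the terms
\[ \Delta D^S(\Phi_0)=x_S^{d-1}B_w^S\,B_P^S\cdot\Delta\prod_{\pi\ne P}B_\pi^S\qquad(S\in\Bal). \]
On $\T$, formula \eqref{gamma} gives $B_P^S=g_S+O(q^{-d})$, where
\[ g_S=\avg_{\chi\in\widehat{k_P^\times}}\ \prod_{i\in S}\Bigl(q^{-d/2}\sum_{u\in k_P^\times}
\overline{\chi^{e_i}\rho_{i,P}}(u)\,\psi(\operatorname{Tr}e_iu)\Bigr). \]

\emph{Suppose $S$ is not symmetric.} Up to sign, $g_S$ is the trace at $1$ of the multiplicative
$!$-convolution of the complexes $[e_i]_*(\cK_{\bar\rho_{i,P}}\otimes\cL(e_iu))[1](\frac12)$, where $[e_i]$ is
the $e_i$th power map. We use the following facts from \cite[\S\S8.4, 8.9]{ESDE}. This convolution is
perverse, of weights at most $0$. Geometrically it is a translate of a hypergeometric complex. Up to
inversion, its two lists of parameters consist of the tame characters $\chi$ with $\chi^{e_i}\rho_{i,P}=1$,
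for the $i\in S$ with $e_i>0$ and with $e_i<0$ respectively. It has a punctual composition factor only if
the two lists agree as multisets. If they differ, its stalks lie in degree $-1$, and $g_S\ll q^{-d/2}$.

Outside a proportion $O(q^{1-d})$ of the $\omega$, we have $\rho_i^{e_j}\ne\rho_j^{e_i}$ whenever $a_i$ and $a_j$
are not proportional. Then indices on different lines of $\Z^r$ contribute disjoint parameters. On one
line, write $a_i=m_iv$ with $v$ primitive and $v\cdot b>0$. Let $\chi^{v\cdot b}\omega^v_P$ have exact order $n$,
which can be any integer prime to $q$. Then $\chi$ occurs once for each $i$ with $n\mid m_i$. If the two lists
agree, then for every such $n$ the numbers of positive and of negative $m_i$ divisible by $n$ agree. This
forces $S$ to be symmetric. Hence a set that is not symmetric contributes $\ll q^{-d/2+O(1)}$ on average.

\emph{Suppose $S$ is symmetric.} The Gauss sums then occur in conjugate pairs, both at $P$ and at $w$. So
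$B_P^S=1+O(q^{-d})$ and $x_S^{d-1}B_w^S=\prod_{i\in S}X_i(x_i)$. As a power series in $x^S$,
\[ \prod_{\pi\ne P}B_\pi^S=\sum_{\substack{f_i\text{ monic},\ P\nmid f_i\\ \Pi^S(f)=1}}\ \prod_i
\omega^{a_i^S}(f_i)\,|f_i|^{-1/2}(x_i^S)^{\deg f_i}. \]
Two monic polynomials of degree less than $d$ that are proportional modulo $P$ are equal. So in total
degree at most $d/C$, averaging over $\omega$ retains exactly the tuples with $\prod_if_i^{a^S_{ij}}=1$ for all
$j$. These give the coefficients of $D(a^S;x^S)$. After multiplication by $\Delta$, both series lie in
$q^{O(1)}\cR$, by the proof of Lemma~\ref{decay}. Their remaining coefficients thus contribute
$\ll q^{-\delta d}$.

We have shown that $\Delta\cdot(M-\cM)\ll q^{-\delta d}$ on $\T$. By Lemma~\ref{mainterm}, replacing $\cM$ by its
Taylor polynomial of degree $2d$ in $\tau$ costs $\ll q^{-d}$. After this replacement, $M-\cM$ lies in a
finite-dimensional space of continuous functions on $\T$ that is independent of $q$. Multiplication by $\Delta$
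is injective on that space, so we may remove $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $q$, $P$, $\theta$ and $x$. For $s\equiv1\bmod d$, the polynomial $P$ stays irreducible over $\F_{q^s}$.
Let $M_s$ and $\cM_s$ be the moment and the main term over that field, with $\theta$ composed with the norm.

Each $L$-function in $M_s$ has degree at most $d-1$. Expand these polynomials, and remove the conditions
$\chi^{a_i}\ne1$ by inclusion--exclusion. Detect $\chi^{a_i}=1$ by averaging $\chi^{a_i}(y_i)$ over
$y_i\in(\F_{q^s}[T]/P)^\times$. By orthogonality,
\[ (q^{sd}-1)^kM_s=\sum_{0\le n_i<d}x^nq^{-s|n|/2}\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}(q^{sd}-1)^{k-|I|}
\sum_{f,y,c}\ \prod_{j=1}^r\theta_j(\operatorname{Norm}c_j). \]
The inner sum is over monic $f_i$ of degree $n_i$ prime to $P$, units $y_i$ for $i\in I$, and scalars
$c_j\in\F_{q^s}^\times$, subject to
\[ \prod_if_i^{a_{ij}}\prod_{i\in I}y_i^{a_{ij}}\equiv c_j\bmod P\qquad(1\le j\le r). \]

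Introduce variables for the inverses modulo $P$. These conditions then define a variety over $\F_q$ by $O(d)$
equations of degree $O(1)$ in $O(d)$ variables. It carries a product of $r$ Kummer sheaves in coordinate
functions. Katz's bound \cite[Theorem 12]{KatzBetti} is exponential in the numbers of variables and equations when
the degrees and the number of Kummer sheaves are bounded. Applied as in \cite{SawShort}, it shows that the sum of the
compactly supported Betti numbers is at most $C^d$.

Let $\cM_s'$ be the Taylor polynomial of degree $2d$ of the function in Lemma~\ref{mainterm}, evaluated at
$\tau=q^{-s/2}$. Its coefficients are at most $C^d$, and $|\cM_s-\cM'_s|\le C^dq^{-sd}$ for $q\ge q_0$. By the trace
formula, there are complex numbers $c_j$ and $\alpha_j$, independent of $s$, such that
\[ (q^{sd}-1)^k(M_s-\cM_s')=\sum_jc_j\alpha_j^s,\qquad\sum_j|c_j|\le C^d. \]

By Proposition~\ref{largeq}, with $\delta\le1$, this is $\ll q^{s(k-\delta)d}$ as $s\to\infty$ with $s\equiv1\bmod d$.
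Group the indices $j$ according to the value of $\alpha_j^d$. For each group with $|\alpha_j|>q^{(k-\delta)d}$, the sum of
$c_j\alpha_j$ over the group must vanish. Otherwise the generating series of our sequence would have a pole inside
its disc of convergence. Now take $s=1$. We obtain
\[ |M(P,\theta;x)-\cM(P,\theta;x)|\le C^dq^{-\delta d}. \]
For $q\ge C^{2/\delta}$, this is at most $q^{-\delta d/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{central}]
Put $y_i=\exp(\alpha_i/d)$ in \eqref{sym}, with the $\alpha_i$ on circles of distinct radii. As $d\to\infty$, we have
$X_j(y_j)\sim y_j^d$, and each $H_J$ tends to
\[ H(1,q^{-1/2})=\prod_\pi(1-|\pi|^{-1})^\kappa B_\pi(a;1,\dots,1)>0. \]
The sum over $J_v$ of $\prod_{j\in J_v}y_j^d\prod_{i\notin J_v}(1-y_i/y_j)^{-1}$ is the Schur function, in the variables of
$I_v$, of the rectangle with $k_{-v}$ rows of length $d$. So \eqref{sym} is $H(1,q^{-1/2})$ times the product of these
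Schur functions, up to an error $o(d^\kappa)$. By Cauchy's formula the same holds at $\alpha=0$. By Weyl's dimension
formula, the Schur function there is asymptotic to $d^{k_vk_{-v}}\prod_{j=0}^{k_v-1}j!/(j+k_{-v})!$.
Theorem~\ref{main} completes the proof.
\end{proof}

\end{document}
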